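\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\CP}{{\cal P}}
\newcommand{\CO}{{\cal O}}
\newcommand{\CK}{{\cal K}}
\newcommand{\CH}{{\cal H}}
\newcommand{\CL}{{\cal L}}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\Pic}{\mathop{\rm Pic}\nolimits}
\newcommand{\Gr}{\mathop{\rm Gr}\nolimits}

\title{\Large\bf Baker-Akhiezer functions and the smallest rank\\ of a semistable bundle without theta divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every compact Riemann surface $C$ of genus $g\ge2$, the smallest rank $r(C)$ of a semistable vector bundle of slope $g-1$ without theta divisor. It equals $4$ if $C$ is hyperelliptic and $5$ otherwise. The best upper bound known for an arbitrary curve was $g+2$. The result answers Beauville's question whether $r(C)$ depends only on $g$, and it decides in every rank whether the generalized theta linear system has base points. The bundles of rank $5$ are glued from five Baker-Akhiezer functions. In rank $4$ we show that the solution of the associated vector Riemann-Hilbert problem is a theta function of second order on the Jacobian, and that the evenness of such functions forces $C$ to be hyperelliptic.
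\end{abstract}

\section{Introduction}

Vector bundles on a compact Riemann surface $C$ of genus $g\ge 2$ can be studied through the homogeneous Riemann-Hilbert problem
\begin{equation}
\Phi^+(t)=\lambda(t)G(t)\Phi^-(t),\qquad t\in\Gamma,
\label{rhp}
\end{equation}
on a small circle $\Gamma\subset C$. The $r\times r$ matrix $G$ is the transition matrix of a bundle $E$. The scalar factor $\lambda$ has index zero and defines a point $u$ of the Jacobian $J$. The solutions of (\ref{rhp}) are the sections of $E\otimes u$.

Let $E$ have slope $g-1$, so that $\chi(E\otimes u)=0$. If the problem has only the trivial solution for some $u$, then $E$ is semistable, and the remaining $u$ form the theta divisor of $E$. Raynaud \cite{ray} discovered that there are semistable bundles {\it without theta divisor}, that is, with
\begin{equation}
H^0(E\otimes u)\ne0\quad\mbox{for all } u\in J.
\label{deg}
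\end{equation}
Up to a twist by a line bundle, they are exactly the base points of the determinant bundle $\CL$ on the moduli space $SU_C(r)$ of semistable bundles with trivial determinant \cite{bnr}, \cite[\S1]{bea3}. Let $r(C)$ be the smallest rank in which they occur.

Raynaud excluded $r=2$ for all curves, and $r=3$ for $g=2$ and for a general curve. Beauville \cite{bea2} excluded $r=3$ for $g=3$. Raynaud's examples have rank $n^g$. Popa \cite{pop1}, Arcara \cite{arc} and Hein \cite{hei} found examples of rank quadratic in $g$. Pauly \cite{pau} then proved that $r(C)\le g+2$ for all curves and $r(C)\le4$ for hyperelliptic curves. The subject is surveyed in \cite{bea1}, \cite{bea3}, \cite{pop2}. Beauville \cite[6.3, 6.4]{bea3} raised the problem of finding $r(C)$ and asked whether it depends only on $g$. To our knowledge it was not known whether $r(C)$ is bounded, nor whether $r(C)>4$ for any curve.

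Our purpose is to prove that
\begin{equation}
r(C)=4\ \mbox{ if $C$ is hyperelliptic},\qquad r(C)=5\ \mbox{ otherwise}.
\label{main}
\end{equation}
The substance of this statement lies in ranks $4$ and $5$; the ranks $r\le3$ (compare \cite[6.2]{bea3}) are disposed of along the way. A vector Riemann-Hilbert problem also appears in Antipov's treatment \cite{ant} of the Chebotarev-Khrapkov matrix. He reduces a vector problem to a scalar one on a Riemann surface, solves it with the Baker-Akhiezer function \cite{kri}, and locates the zeros of that function by Jacobi inversion. Theta functions and Jacobi inversion occur here too, with the point $u$ of the Jacobian as the variable. The study of a bundle through the cohomology of all its twists goes back to \cite{ray}.

Section 2 collects standard facts on the Jacobian. In section 3 we glue scalar Baker-Akhiezer functions into solutions of (\ref{rhp}) that exist for all $u$; this gives the upper bounds in (\ref{main}). In section 4 we start from a bundle of rank $r\le4$ with the property (\ref{deg}), prove that $r=4$, and show that the solution is a theta function of second order. In section 5 we deduce that $C$ is hyperelliptic and state the theorem.

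\section{Divisors on the Jacobian and the scalar problem}

Write $J_d=\Pic^d(C)$ and $J=J_0$, and let $K$ be the canonical class. Tensor products of line bundles are often written additively, so that $u+x$ means $u\otimes\CO(x)$ for $x\in C$. For $M\in J_{g-1}$ put
$$
\Theta_M=\{u\in J:\ h^0(M+u)>0\}.
$$
These divisors are irreducible and pairwise distinct. Let $\CP$ be the Poincar\'e bundle on $C\times J_d$, trivial over a fixed point of $C$, and let $\CP_y$ be its restriction to $\{y\}\times J_d$. The projection to $J_d$ is denoted by $\pi$, and bundles on a factor are not distinguished from their pull-backs. For a bundle $E$ put $E^\sharp=E^\vee\otimes K$.

We use the following classical facts; see \cite[Ch.~4, 5, 11]{bl} and \cite[Ch.~VII]{acgh}.

\medskip
(i) Identify $\Pic^0(J)$ with $J$ by the principal polarization. The {\it class} of a line bundle $L$ on $J$ (or $J_d$) is the endomorphism $l$ of $J$ defined by $t_c^*L=L+l(c)$, where $t_c$ is translation by $c$. The class of $\Theta_M$ is $1$. A class acts on the tangent space of $J$ as a self-adjoint operator. Its eigenvalues are algebraic integers, and all their conjugates are eigenvalues too. A nonzero effective divisor has class $l\ge0$, $l\ne0$. The degree of $L$ on any translate of $C$ or of $-C$ equals $\tr l$.

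The norm of a nonzero algebraic integer is a nonzero integer. Therefore
\begin{equation}
-1<l<1\quad\Longrightarrow\quad l=0 .
\label{small}
\end{equation}
If $0\le l\le1$, then (\ref{small}) applied to $l(1-l)$ shows that $l$ is idempotent. A nontrivial self-adjoint idempotent would split $J$ as a polarized product, which is impossible because $\Theta_M$ is irreducible. Thus
\begin{equation}
0\le l\le 1\quad\Longrightarrow\quad l=0\ \mbox{ or }\ l=1 .
\label{idem}
\end{equation}

(ii) Let $Z\subset J_{-1}$ be a prime divisor of class $z$. For general $u\in J$ the divisor $D_u=\{y\in C:\ u-y\in Z\}$ is reduced of degree $\tr z$, and its linear equivalence class is $z(u)+{\rm const}$. For $z=1$ this is Riemann's solution of the Jacobi inversion problem.

\medskip
(iii) For a bundle $F$ of rank $s$ on $C$, the complex $R\pi_*(F\otimes\CP)$ is represented by a map of vector bundles $\CK^0\to\CK^1$ on $J_d$, and $\det\CK^1-\det\CK^0$ has class $s$. The transposed map represents $R\pi_*(F^\sharp\otimes\CP^{-1})$.

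\medskip
(iv) Let $N\in J_g$. The divisor $\{(y,u):\ h^0(N+u-y)>0\}$ on $C\times J$ is the zero divisor of a section
\begin{equation}
\psi_N\in H^0(C\times J,\ N\otimes A_N\otimes\CP),
\label{ba}
\end{equation}
where $A_N$ is a line bundle on $J$ of class $1$. For fixed $y$ its divisor is $\Theta_{N-y}$. For fixed $u$ with $h^0(N+u)=1$ it spans $H^0(N+u)$. In coordinates $\psi_N$ is the theta function in the numerator of the Baker-Akhiezer function, the exponential factor being absorbed in $\CP$.

\medskip
(v) Theta functions of second order are even. That is, the map defined by the linear system $|\Theta_M+\Theta_{M'}|$ is invariant under the reflection $u\mapsto K-M-M'-u$.

\medskip
We shall also use repeatedly that the differences $x-x'$ of general points of $C$ generate $J$. In particular, a rational map on $J_d$ invariant under all these translations is constant.

\section{Bundles glued from Baker-Akhiezer functions}

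Let $n=5$, or let $n=4$ and $C$ be hyperelliptic. Indices are taken modulo $n$. We need distinct points $y_i\in C$ and distinct classes $M_i\in J_{g-1}$ such that
\begin{equation}
M_{i+1}+y_i=M_{i-1}+y_{i-1}=:N_i\quad\mbox{for all } i,\qquad h^0(N_0-M_2)=0 .
\label{cyc}
\end{equation}

For $n=5$ take five distinct points, no two of which add up to a $g^1_2$. The equations prescribe the differences $M_{i+1}-M_{i-1}=y_{i-1}-y_i\ne0$ along the single cycle $0,2,4,1,3$. These differences sum to zero, so a solution exists. The class $N_0-M_2=y_2+y_4-y_3$ is not effective. Since $N_0=M_1+y_0$, this gives $M_1\ne M_2$, and by cyclic symmetry $M_i\ne M_{i+1}$ for all $i$.

For $n=4$ take four distinct points with $y_0+y_2\sim y_1+y_3$. The equations are then solvable with $M_0$ and $M_1$ arbitrary, and a general choice of $M_1$ meets all the requirements.

Let $\vartheta_i$ be a section of $\CO(\Theta_{M_i})$ with divisor $\Theta_{M_i}$, and put
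\begin{equation}
\sigma_i(y,u)=\vartheta_i(u)\,\psi_{N_i}(y,u).
\label{prod}
\end{equation}
At $y=y_i$ the sections $\psi_{N_i}$ and $\psi_{N_{i+1}}$ have the divisors $\Theta_{M_{i+1}}$ and $\Theta_{M_i}$. Hence $\sigma_i$ and $\sigma_{i+1}$ have there the same divisor $\Theta_{M_i}+\Theta_{M_{i+1}}$. It follows that the bundle $A=A_{N_i}(\Theta_{M_i})$, of class $2$, does not depend on $i$. It also follows that there is an isomorphism of fibres $(N_i)_{y_i}\cong(N_{i+1})_{y_i}$ carrying $\sigma_i(y_i,\cdot)$ to $\sigma_{i+1}(y_i,\cdot)$.

Let $E\subset N_0\oplus\dots\oplus N_{n-1}$ be the sheaf of sections whose $i$-th and $(i+1)$-st components agree at $y_i$ under this isomorphism, for each $i$. It is a bundle of rank $n$ and degree $n(g-1)$, and $\sigma=(\sigma_i)$ is a nonzero section of $E\otimes A\otimes\CP$. By semicontinuity $E$ has the property (\ref{deg}).

It remains to prove that $E$ is semistable. Let $\Omega\subset J$ be the set where $h^0(N_i+u)=1$ for all $i$ and at most one $\vartheta_i$ vanishes. Its complement has codimension at least $2$. For $u\in\Omega$ the sections of $E\otimes u$ are the vectors $(c_i\psi_{N_i})$ with
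\begin{equation}
c_i\,\vartheta_{i+1}(u)=c_{i+1}\,\vartheta_i(u)\quad\mbox{for all } i .
\end{equation}
This system has the single solution $c_i=\vartheta_i(u)$ up to a factor. So $H^0(E\otimes u)$ is the line spanned by $\sigma(\cdot,u)$.

Suppose that $F\subset E$ is a subbundle of rank $s$ with $\chi(F)>0$. Then $\chi(F)=1$, and for $u\in\Omega$ we have $H^0(F\otimes u)=H^0(E\otimes u)$ and $H^1(F\otimes u)=0$. Thus $\sigma$ takes its values in $F$, and $\pi_*(F\otimes\CP)=A^{-1}$ on $\Omega$. By (iii), $s=2$.

For every $y\in C$ the sections $\sigma_0(y,\cdot)$ and $\sigma_2(y,\cdot)$ are linearly independent. Indeed, the second vanishes on $\Theta_{M_2}$, while the divisor of the first is $\Theta_{M_0}+\Theta_{N_0-y}$, which does not contain $\Theta_{M_2}$ by (\ref{cyc}). Hence the projection $F\to N_0\oplus N_2$ is surjective on every fibre and is an isomorphism. This gives $\chi(F)=2$, a contradiction. We have proved the following.

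\medskip
{\it Every curve carries a semistable bundle of rank $5$ without theta divisor, and every hyperelliptic curve carries one of rank $4$.}
\medskip

The second assertion is due to Pauly \cite{pau}. For $n=3$ the gluing is also possible, but the three products (\ref{prod}) are linearly dependent by Fay's trisecant identity \cite{fay}, and the bundle is unstable.

\section{Dependence of the solution on the point of the Jacobian}

From now on $E$ is a semistable bundle of slope $g-1$ and rank $r\le4$ with the property (\ref{deg}). By Serre duality $E^\sharp$ is such a bundle too, so everything proved for $E$ applies to $E^\sharp$.

\subsection{Two nested families of subspaces}

We begin with a statement about the Jacobian alone.

\medskip
{\it Let $V$ be a vector space, and let $U:J_d\dashrightarrow\Gr(k,V)$ and $S:J_{d+1}\dashrightarrow\Gr(m,V)$ be nonconstant rational maps such that $U(u)\subset S(u+x)$ for general $u\in J_d$ and $x\in C$. Then $m\ge k+2$.}
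\medskip

If $m=k$, then $U(u)=U(u+x-x')$ and $U$ is constant. Suppose that $m=k+1$. Both maps are defined outside codimension $2$, so they are defined along a general translate of $C$ or $-C$. By (i), the tautological bundles have degrees $-d_U$ and $-d_S$ on such curves, the same for both signs.

Fix general $u\in J_d$ and $x_0\in C$. Consider, as $x$ runs over $C$, the map of bundles
$$
U(u+x-x_0)\longrightarrow S(u+x)/U(u).
$$
The target is a line bundle of degree $-d_S$. The map is nonzero because $U$ is not constant, and it vanishes at $x=x_0$. Its kernel is a subsheaf of a trivial bundle and so has degree at most $0$. Therefore $-d_U\le-d_S-1$.

Now fix a general $v\in J_{d+2}$ and consider
$$
S(v-x)/U(v-x-x_0)\longrightarrow V/S(v-x_0).
$$
The source is a line bundle of degree $d_U-d_S$ and the target is trivial. The map is nonzero because $S$ is not constant, and it vanishes at $x=x_0$. Therefore $d_U-d_S\le-1$. The two inequalities are incompatible, and the statement follows.

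\subsection{The number of solutions}

For general $u\in J$ let $U_u\subset E$ be the smallest subbundle with $H^0(U_u\otimes u)=H^0(E\otimes u)$. For general $v\in J_1$ let $S_v\subset E$ be the smallest subbundle containing $U_{v-x}$ for general $x\in C$. Denote their ranks by $k\ge1$ and $m$.

Suppose that $S_v=F$ does not depend on $v$. Then $H^0(F\otimes u)=H^0(E\otimes u)\ne0$ for general $u$, and $F\otimes v$ is generically generated by its sections for general $v$. The latter property gives $h^1(F\otimes u)=h^1(F\otimes(u+x))$ for general $u$ and $x$. So every section of $(F\otimes u)^\sharp$ vanishes at a general point of $C$, and $H^1(F\otimes u)=0$. Then $\chi(F)>0$, contrary to semistability.

Thus $S_v$ varies with $v$. In particular $m\le r-1$, and $U_u$ varies with $u$. Applying section 4.1 to the fibres at a general point of $C$, we get $k+2\le m\le r-1$. Hence
\begin{equation}
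r=4,\qquad k=1,\qquad m=3 .
\label{km}
\end{equation}

If $E\otimes w$ had a section for general $w\in J_{-1}$, the line subbundle spanned by it would equal $U_{w+x}$ for general $x$, and $U_u$ would be constant. So
\begin{equation}
h^0(E\otimes w)=0\quad\mbox{for general } w\in J_{-1}.
\label{neg}
\end{equation}
Since $k=1$, it follows that $h^0(E\otimes u)=1$ for general $u\in J$: otherwise some section of $U_u\otimes u$ would vanish at a general point $x$, against (\ref{neg}).

The sheaves $\pi_*(E\otimes\CP)$ and $\pi_*(E^\sharp\otimes\CP^{-1})$ on $J$ are therefore reflexive of rank one, hence invertible. Denote them by $A^{-1}$ and $A'^{-1}$, and let $a$, $a'$ be the classes of $A$, $A'$. We obtain sections
\begin{equation}
\sigma\in H^0(E\otimes A\otimes\CP),\qquad \tau\in H^0(E^\sharp\otimes A'\otimes\CP^{-1})
\end{equation}
on $C\times J$. Their restrictions $\sigma_u\in H^0(E\otimes u)$ and $\tau_u\in H^0(E^\sharp\otimes u^{-1})$ are nonzero for $u$ outside a set of codimension $2$. We write $\sigma(y)$ and $\tau(y)$ for the restrictions to $\{y\}\times J$.

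\subsection{Zeros of the solution}

We now sharpen (\ref{neg}).

\medskip
{\it The set of $w\in J_{-1}$ with $h^0(E\otimes w)>0$ has codimension at least $2$.}
\medskip

Suppose that it contains a prime divisor $Z$ of class $z$, and put $n=\tr z>0$. Let $u$ be general and $y\in D_u$. The bundle $E\otimes u$ has a section vanishing at $y$, and this section is a multiple of $\sigma_u$. So $\sigma_u$ vanishes on the reduced divisor $D_u$, that is, $h^0(E\otimes(u-D_u))>0$.

By (ii) the classes $u-D_u$ are dense in a translate $Y\subset J_{-n}$ of the image of $1-z$. Consequently $E\otimes w$ has a section for every $w$ in the sum of $Y$ and $n-1$ copies of $C$. By (\ref{neg}) this sum is not all of $J_{-1}$. Adding a copy of $C$ to a proper irreducible closed subvariety raises its dimension by one. Hence $\dim Y+n-1\le g-1$, that is,
$$
\tr z\le\dim\ker(1-z).
$$
As $z\ge0$, all eigenvalues of $z$ are $0$ or $1$. By (\ref{idem}), $z=1$ and $n=g$. But then $E$ contains the line bundle $D_u-u$ of degree $g$, contrary to semistability. This proves the assertion.

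If $\sigma_u\ne0$ vanishes at $y$, then $h^0(E\otimes(u-y))>0$. We conclude that
\begin{equation}
\mbox{for every } y\in C,\ \ \sigma(y)\mbox{ and }\tau(y)\mbox{ vanish only in codimension}\ge2 .
\label{prim}
\end{equation}

\subsection{The order of the solution as a theta function}

Apply (iii) to $E$ on $J$. The map $\CK^0\to\CK^1$ has generic corank one. Its kernel and the kernel of its transpose are generated by $\sigma$ and $\tau$, which have no divisorial zeros. So its adjugate equals $\sigma\otimes\tau$ times a nonzero regular section of $\det\CK^1-\det\CK^0-A-A'$. Therefore
\begin{equation}
a+a'\le4 .
\label{up}
\end{equation}

For a lower bound consider $\CH=\pi_*(E\otimes\CP)$ on $J_1$. By section 4.3 applied to $E^\sharp$, we have $H^1(E\otimes v)=0$ outside codimension $2$. Off that set $\CH$ is a bundle of rank $4$, and $\det\CH$ has class $-4$.

For general $v$ the sections $\sigma_{v-x}$, $x\in C$, span $H^0(E\otimes v)$. Indeed, evaluation of their span at a general point $y$ has rank $m=3$, and its kernel contains $\sigma_{v-y}$. So for general $x_1,\dots,x_4$ the determinant $\sigma_{v-x_1}\wedge\dots\wedge\sigma_{v-x_4}$ is a nonzero section of the line bundle
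$$
R=\det\CH+t_{-x_1}^*A+\dots+t_{-x_4}^*A
$$
on $J_1$, whose class is $4(a-1)$. Hence $a\ge1$.

Suppose that $1$ is an eigenvalue of $a$, and let $X\ne0$ be the identity component of $\ker(a-1)$. The bundle $R$ is numerically trivial on the cosets of $X$ and has a nonzero section. So it is trivial on a general coset, for all general $x_i$. Replacing $x_1$ by $x_1'$ changes $R$ by the element $a(x_1-x_1')$ of $\Pic^0(J)$. Since $a$ is self-adjoint and equals $1$ on $X$, this element has the same restriction to $X$ as $x_1-x_1'$. That restriction is nontrivial for general $x_1,x_1'$, because these differences generate $J$ and $\Pic^0(J)\to\Pic^0(X)$ is onto. This is a contradiction.

Thus $a>1$, and likewise $a'>1$. By (\ref{up}) both $a-2$ and $a'-2$ lie strictly between $-1$ and $1$. Now (\ref{small}) gives
\begin{equation}
a=a'=2 .
\label{two}
\end{equation}
In other words, the components of $\sigma(y)$ and $\tau(y)$ are theta functions of second order.

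\section{Hyperellipticity of the curve}

\subsection{The reflection of the Jacobian}

For $y\in C$ let
$$
f_y:J\dashrightarrow{\mathbb P}(E_y),\qquad f'_y:J\dashrightarrow{\mathbb P}(E_y^\vee)
$$
be the maps to the spaces of lines defined by $\sigma(y)$ and $\tau(y)$. By (\ref{prim}) they pull $\CO(1)$ back to $A\otimes\CP_y$ and $A'\otimes\CP_y^{-1}$, which have class $2$. Hence
\begin{equation}
\mbox{a translation preserving } f_y \mbox{ or } f'_y \mbox{ has order at most } 2 .
\label{tors}
\end{equation}

By (iv) and (\ref{two}), we have $A\otimes\CP_y=\CO(\Theta_{N-y}+\Theta_M)$ with fixed $N\in J_g$ and $M\in J_{g-1}$. The same holds for $A'\otimes\CP_y^{-1}$ with $-y$ replaced by $+y$ and a fixed class of degree $g-2$ in place of $N$. By (v) there are therefore $\Lambda\in J_{-1}$ and $\Lambda'\in J_1$ such that, for every $y$,
\begin{equation}
f_y(\Lambda+y-u)=f_y(u),\qquad f'_y(\Lambda'-y-u)=f'_y(u).
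\label{even}
\end{equation}
For $x\in C$ introduce the reflection
\begin{equation}
u'=\iota_x(u)=\Lambda+x-u .
\end{equation}
Then (\ref{even}) yields
\begin{equation}
f_y(u')=f_y(u+y-x),\qquad f'_y(u')=f'_y(u+\Lambda'-\Lambda-x-y).
\label{shift}
\end{equation}

Let $x\ne y$. The pairing of $\tau_u$ with $\sigma_{u+y-x}$ is a differential on $C$ with at most a simple pole at $y$. Its residue must vanish, so $f'_y(u)$ annihilates $f_y(u+y-x)$. By continuity this holds for $x=y$ as well. Using (\ref{shift}), and then exchanging $u$ and $u'$, we find that identically on $C$
\begin{equation}
\langle\tau_u,\sigma_u\rangle=\langle\tau_u,\sigma_{u'}\rangle=\langle\tau_{u'},\sigma_u\rangle=\langle\tau_{u'},\sigma_{u'}\rangle=0 .
\label{orth}
\end{equation}
By (\ref{tors}) and (\ref{shift}), neither $\sigma_u\wedge\sigma_{u'}$ nor $\tau_u\wedge\tau_{u'}$ is identically zero for general $(u,x)$.

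We claim that $\tau_u\wedge\tau_{u'}$ has a zero on $C$ for general $(u,x)$. Otherwise the map
$$
(\tau_u,\tau_{u'}):\ E\longrightarrow(K-u)\oplus(K-u')
$$
is surjective, and its kernel $F$ has rank $2$ and degree $4(g-1)-2(2g-2)=0$. By (\ref{orth}), the sections $\sigma_u$ and $\sigma_{u'}$ give an injective map $u^{-1}\oplus u'^{-1}\to F$. Both sides have degree $0$, so it is an isomorphism. This is impossible, because by (\ref{shift}) the vectors $\sigma_u(x)$ and $\sigma_{u'}(x)$ are proportional.

Consequently the nonzero section
\begin{equation}
\omega(u,x,y)=\tau_u(y)\wedge\tau_{\iota_x(u)}(y)
\end{equation}
vanishes on a prime divisor ${\cal D}\subset J\times C\times C$.

\subsection{The divisor of zeros}

We show that $\cal D$ does not dominate $C\times C$. Fix a general $y$ and put $B=A'\otimes\CP_y^{-1}$. For general $x$ let $F_x\subset J$ be the divisorial part of the zero scheme of $\tau(y)\wedge\iota_x^*\tau(y)$, and let $\varphi\ge0$ be its class. We have to prove that $\varphi=0$.

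Fix a general point $x_0$. The map $x\mapsto\CO(F_x)$ extends to a morphism on $C$, so by the universal property of the Jacobian
$$
\CO(F_x)=\CO(F_{x_0})+\beta(x-x_0)
$$
for an endomorphism $\beta$ of $J$. The divisor $F_x$ is invariant under $\iota_x=\iota_{x_0}\circ t_{x_0-x}$, and a reflection acts on $\Pic^0(J)$ as $-1$. Hence also
$$
\CO(F_x)=\iota_x^*\CO(F_x)=\CO(F_{x_0})-\varphi(x-x_0)-\beta(x-x_0).
$$
It follows that
\begin{equation}
\varphi=-2\beta .
\label{half}
\end{equation}
In particular $\beta$ is self-adjoint and $-\beta\ge0$. In the same way $\iota_x^*B=\iota_{x_0}^*B-2(x-x_0)$.

Take general $x_1,x_2$ and form
\begin{equation}
\tau(y)\wedge\iota_{x_1}^*\tau(y)\wedge\iota_{x_2}^*\tau(y).
\label{triple}
\end{equation}
By (\ref{km}) for $E^\sharp$, for general $u$ the points $f'_y(\Lambda+x-u)$, $x\in C$, span a projective plane. By (\ref{orth}) it is the plane annihilating $\sigma_u(y)$, and it contains $f'_y(u)$. Hence (\ref{triple}) is nonzero and, under $\bigwedge^3E_y^\vee\cong E_y$, it is proportional to $\sigma(y)$. By (\ref{prim}) the factor of proportionality is regular.

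This factor vanishes on $F_{x_1}+F_{x_2}$. To see this, work near a general point of a component of that divisor. There $\tau(y)\ne0$ by (\ref{prim}), so $\iota_{x_j}^*\tau(y)$ is congruent to a multiple of $\tau(y)$ modulo the local equation of $F_{x_j}$. Thus (\ref{triple}) is divisible by the product of the two equations.

We obtain a nonzero section of the line bundle
$$
R'=B+\iota_{x_1}^*B+\iota_{x_2}^*B-(A\otimes\CP_y)-\CO(F_{x_1})-\CO(F_{x_2}),
$$
whose class is $4-2\varphi=4(1+\beta)$. So $0\le-\beta\le1$, and by (\ref{idem}) either $\beta=0$ or $\beta=-1$.

If $\beta=-1$, then $R'$ has class $0$ and a nonzero section, so it is trivial for all general $x_1,x_2$. But replacing $x_1$ by $x_1'$ changes $R'$ by $(-2-\beta)(x_1'-x_1)=x_1-x_1'\ne0$. Hence $\beta=0$, and $\varphi=0$ by (\ref{half}).

It follows that ${\cal D}=J\times\Delta$ for an irreducible curve $\Delta\subset C\times C$. For $(x,y)\in\Delta$ we have $f'_y(u')=f'_y(u)$ identically in $u$. By (\ref{shift}) and (\ref{tors}), the class $\Lambda'-\Lambda-x-y$ is then a point of order at most $2$. So the class of $x+y$ is constant along $\Delta$. These divisors form a pencil of degree $2$, and $C$ is hyperelliptic.

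\subsection{Base points of the generalized theta system}

Adding line bundles of degree $g-1$ to $E$ as direct summands preserves both semistability and the property (\ref{deg}). Sections 3, 4, 5.1 and 5.2, together with the description of base points in \cite{bnr}, therefore give the following result.

\medskip
{\sl Theorem. Let $C$ be a smooth complex projective curve of genus $g\ge2$. A semistable vector bundle $E$ on $C$ of rank $r$ and slope $g-1$, such that $H^0(E\otimes u)\ne0$ for all $u\in\Pic^0(C)$, exists if and only if $r\ge5$, or $r=4$ and $C$ is hyperelliptic.

Equivalently, for $r\ge2$ the linear system $|\CL|$ on $SU_C(r)$ is base point free if and only if $r\le3$, or $r=4$ and $C$ is not hyperelliptic. In particular, $r(C)$ is given by (\ref{main}), and in every genus $g\ge3$ it takes both values $4$ and $5$.}

\section*{Conclusions}

We have found the smallest rank of a semistable bundle without theta divisor on every complex curve of genus at least $2$. It does not grow with the genus, and it distinguishes hyperelliptic curves from all others. The upper bound comes from a cycle of Baker-Akhiezer functions, which closes up on any curve when its length is $5$ and needs a $g^1_2$ when its length is $4$. The lower bound comes from identifying the solution of the vector problem with a theta function of second order.

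The theorem has two immediate consequences for a non-hyperelliptic curve. The theta map $SU_C(4)\to|4\Theta|$ is a morphism, and it is finite because $\CL$ is ample. Also, the bundles of rank $5$ in section 3 are stable, since otherwise one of their Jordan-H\"older factors would be a bundle of smaller rank without theta divisor. We have not described the whole base locus in rank $5$, and we have worked only over the complex numbers.

\begin{thebibliography}{99}

\bibitem{ant}
Antipov, Y. A.: The Baker-Akhiezer function and factorization of the Chebotarev-Khrapkov matrix. arXiv:1401.1253 (2014)

\bibitem{acgh}
Arbarello, E., Cornalba, M., Griffiths, P. A. and Harris, J.: Geometry of Algebraic Curves, Vol. I.\ Springer, New York (1985)

\bibitem{arc}
Arcara, D.: A lower bound for the dimension of the base locus of the generalized theta divisor. C. R. Math. Acad. Sci. Paris 340 131-134 (2005)

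\bibitem{bea1}
Beauville, A.: Vector bundles on curves and generalized theta functions: recent results and open problems. In: Current Topics in Complex Algebraic Geometry, MSRI Publ. 28 17-33 (1995)

\bibitem{bea2}
Beauville, A.: Vector bundles and theta functions on curves of genus 2 and 3. Amer. J. Math. 128 607-618 (2006)

\bibitem{bea3}
Beauville, A.: Vector bundles on curves and theta functions. In: Moduli Spaces and Arithmetic Geometry, Adv. Stud. Pure Math. 45 145-156 (2006); arXiv:math/0502179

\bibitem{bnr}
Beauville, A., Narasimhan, M. S. and Ramanan, S.: Spectral curves and the generalised theta divisor. J. Reine Angew. Math. 398 169-179 (1989)

\bibitem{bl}
Birkenhake, C. and Lange, H.: Complex Abelian Varieties, 2nd edn. Springer, Berlin (2004)

\bibitem{fay}
Fay, J. D.: Theta Functions on Riemann Surfaces. Lecture Notes in Math. 352, Springer, Berlin (1973)

\bibitem{hei}
Hein, G.: Raynaud vector bundles. arXiv:0706.3970 (2007)

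\bibitem{kri}
Krichever, I. M.: Methods of algebraic geometry in the theory of non-linear equations. Russian Math. Surveys 32:6 185-213 (1977)

\bibitem{pau}
Pauly, C.: On the base locus of the linear system of generalized theta functions. Math. Res. Lett. 15 699-703 (2008); arXiv:0707.3364

\bibitem{pop1}
Popa, M.: On the base locus of the generalized theta divisor. C. R. Acad. Sci. Paris S\'er. I Math. 329 507-512 (1999)

\bibitem{pop2}
Popa, M.: Generalized theta linear series on moduli spaces of vector bundles on curves. arXiv:0712.3192 (2007)

\bibitem{ray}
Raynaud, M.: Sections des fibr\'es vectoriels sur une courbe. Bull. Soc. Math. France 110 103-125 (1982)

\end{thebibliography}

\end{document}
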